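\documentclass[12pt]{amsart}

\usepackage{amsthm, amssymb, fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title[The Waring--Goldbach problem in sets of primes]{On the Waring--Goldbach problem for large powers\\ in dense sets of primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P32, 11P05, 11P55, 11B30.}

\begin{abstract}
Let $k$ be large, and let $s\ge \frac{19}{5}k\log k+k\log\log k$. We show that every large integer satisfying the usual congruence condition is a sum of $s$ $k$th powers of primes taken from any given set of relative density greater than $\frac12$. The density $\frac12$ is best possible, and all but $12k$ of the primes may be taken from an arbitrary set with $X^{1-c(k)}$ members in each interval $(X,2X]$. Earlier work required about $4k\log k$ variables for the set of all primes, and more than $k^2$ for dense subsets.
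\end{abstract}
\maketitle

\section{Introduction}
When $s>k$, one expects that only congruences can prevent a large integer $n$ from being written as
\begin{equation}\label{1.1}
n=p_1^k+p_2^k+\dots+p_s^k
\end{equation}
with $p_1,\dots,p_s$ prime. For a prime $p$ with $p^\theta\,\|\,k$, let $\gamma=\theta+2$ if $p=2$ and $k$ is even, and let $\gamma=\theta+1$ in all other cases. Put
\[
K(k)=\prod_{(p-1)\mid k}p^\gamma .
\]
The $k$th power of any large prime is congruent to $1$ modulo $K(k)$. Accordingly, $H(k)$ denotes the least $s$ for which \eqref{1.1} is soluble for all large $n\equiv s\pmod{K(k)}$.

Hua \cite{Hua38} proved that $H(k)\le 2^k+1$, and later that $H(k)\le k(4\log k+2\log\log k+O(1))$ (see \cite{Hua65}). Kumchev and Wooley \cite{KW16} obtained $H(k)\le (4k-2)\log k+k-7$ for large $k$, and then \cite{KW17} sharpened this to
\begin{equation}\label{1.2}
H(k)\le (4k-2)\log k-(2\log 2-1)k-3.
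\end{equation}
A second line of research asks whether \eqref{1.1} remains soluble when the primes are confined to a given set $\cP$, of which only the density is known. The case $k=1$ was treated by Li and Pan \cite{LP} and by Shao \cite{Shao}, and the analogue for Waring's problem by Salmensuu \cite{Sal}. Gao \cite{Gao} solved \eqref{1.1} in sets of lower relative density exceeding $1-1/(2k)$. The last two results require more than $k^2+k$ variables.

We show that dense sets of primes need fewer variables than \eqref{1.2} allows for the set of all primes.

\begin{theorem}\label{th1}
Let $k$ be large, and suppose that
\begin{equation}\label{1.3}
s\ge \tfrac{19}{5}k\log k+k\log\log k.
\end{equation}
Let $\cP$ be a set of primes having either relative density greater than $\frac12$, or lower relative density at least $1-2/(3k)$. Then every sufficiently large $n\equiv s\pmod{K(k)}$ has a representation \eqref{1.1} with $p_1,\dots,p_s\in\cP$. In particular, $H(k)\le(\frac{19}{5}+o(1))k\log k$.
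\end{theorem}

The density $\frac12$ cannot be admitted for any $s$. Indeed, take the primes $p\equiv1\pmod 4$ when $k$ is odd, and the primes $p\equiv\pm1\pmod 8$ when $k$ is even. All of these satisfy $p^k\equiv 1\pmod{2^{\gamma+1}}$, where $2^\gamma\,\|\,K(k)$. As for the second hypothesis, one may delete the primes in $[(n/s)^{1/k},n^{1/k}]$ for a sparse sequence of $n$, and so the conclusion fails for a set of lower relative density $s^{-1/k}$. For the least $s$ in \eqref{1.3}, this is $1-(1+o(1))(\log k)/k$.

Theorem \ref{th1} is a special case of a result in which most of the primes come from a thin set.

\begin{theorem}\label{th2}
For each large $k$ there is a number $c(k)>0$ with the following property. Let $\cP$ be a set of primes with
\begin{equation}\label{1.4}
\liminf_{X\to\infty}\frac{k}{(2^k-1)X^k}\sum_{\substack{X<p\le 2X\\ p\in\cP}}p^{k-1}\log p>\frac12,
\end{equation}
and let $\cQ$ be any set of primes with at least $X^{1-c(k)}$ members in $(X,2X]$ for all large $X$. If $s$ satisfies \eqref{1.3}, then every sufficiently large $n\equiv s\pmod{K(k)}$ has a representation \eqref{1.1} with $p_i\in\cP$ for $i\le 12k$, and $p_i\in\cQ$ for $i>12k$.
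\end{theorem}

We do not reach the expected bound $H(k)\ll k$. Chow and Dietmann \cite{CD} have recently obtained a linear bound in Waring's problem, but their proof depends on factoring the variables.

The arguments of Hua and of Kumchev and Wooley use diminishing ranges inside a mean value. They spend two variables to pass from primes of size $X^{1-1/k}$ to primes of size $X$. We instead approximate the representation function pointwise by a function whose Fourier transform has small $L^1$-norm. Over about half of the scales, this allows the same passage to be made with only $\frac95$ variables on average. Each step produces an error which is large only on a sparse set, and the convexity of $x^k$ shows that the next few variables avoid this set, whatever integer is being represented. Only the cardinalities of the sets of variables enter this argument.

We record the exponential sum estimates that we need in \S2, and construct the approximation in \S3. In \S4 we combine it with Green's transference principle \cite{Green}, in a form close to that used for powers of primes by Chow \cite{Chow}. The theorems are deduced in \S5.

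The integer $k$ is fixed and large throughout. Implied constants may depend on $k$, and on $\eps$ where an arbitrary positive number $\eps$ appears. We write $e(z)=e^{2\pi iz}$, and $\|z\|$ for the distance from $z$ to $\mathbb Z$. For finitely supported functions on $\mathbb Z$ we put $\widehat f(\alpha)=\sum_u f(u)e(\alpha u)$ and $f*g(u)=\sum_vf(v)g(u-v)$. Finally, we fix
\begin{equation}\label{1.5}
\delta=1/\log k\quad\text{and}\quad \rho=\tfrac59-2\delta .
\end{equation}

\section{Estimates for exponential sums}
We begin with Weyl sums over short intervals. Let $X$ be large, put $H=X^{1-\rho}$, and let $N$ be an integer with $N\asymp X^{k-\rho}$. For integers $t$ and $m$, define
\begin{equation}\label{2.1}
I_t=\{x\in\mathbb Z\cap(X,2X]: |x^k-tN|<N\},\qquad S_t(m)=H^{-1}\sum_{x\in I_t}e(mx^k/N).
\end{equation}
Each $I_t$ consists of $O(H)$ consecutive integers.

\begin{lemma}\label{lem2.1}
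There is a number $\kappa=\kappa(k)>0$ such that
\begin{align}
S_t(m)&\ll(1+|m|)^{-1}&&(|m|\le\kappa H),\label{2.2}\\
\sum_t|S_t(m)|&\ll X^\rho H^{-1}\log X&&(\kappa H<|m|\le X^\rho),\label{2.3}\\
\sum_t|S_t(m)|^2&\ll X^\rho H^{-1}(\log X)^3&&(\kappa H<|m|\le X^{2\rho}).\label{2.4}
\end{align}
\end{lemma}

\begin{proof}
We may suppose that $m\ge1$. Put $\varphi(x)=mx^k/N$, so that $\varphi'(x)\asymp m/H$ and $\varphi''(x)\asymp m/(HX)$ for $x\asymp X$. The bound \eqref{2.2} follows from the Kusmin--Landau inequality \cite[Theorem 2.1]{GK}.

In proving \eqref{2.3} we need consider only non-empty $I_t$. Put $x_t=(tN)^{1/k}$. As $m\le X/H$, the function $\varphi(x)-\varphi'(x_t)x$ has variation $O(1)$ on $I_t$, and partial summation gives
\[
S_t(m)\ll\min\{1,(H\|\varphi'(x_t)\|)^{-1}\}.
\]
Since $x_{t+1}-x_t\asymp H$, the numbers $\varphi'(x_t)$ are spaced $\gg m/X$ apart, and they lie in an interval of length $O(m/H)$. An arc of length $1/H$ modulo $1$ therefore contains $\ll (m/H)\cdot X/(mH)=X^\rho/H$ of them. Summing over such arcs gives \eqref{2.3}.

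For \eqref{2.4}, take an integer $H'\asymp H$ that is at least twice the cardinality of every $I_t$, and put
\[
V(z,\beta)=\sum_{1\le y\le H'}e(\varphi(z+y)+\beta y).
\]
If $I_t\subseteq(z,z+H']$, then by completing the sum and applying Cauchy's inequality we have
\[
H^2|S_t(m)|^2\ll(\log X)\int_0^1|V(z,\beta)|^2\min\{H',\|\beta\|^{-1}\}\,{\rm d}\beta.
\]
Each non-empty $I_t$ admits $\gg H$ such integers $z$, all in $(X/2,2X]$, and each $z$ serves $O(1)$ values of $t$. Hence
\[
\sum_t|S_t(m)|^2\ll H^{-3}(\log X)^2\sup_\beta\sum_{X/2<z\le2X}|V(z,\beta)|^2.
\]
We expand the square. When $|y-y'|=h\ge1$, the first and second derivative tests \cite[Theorems 2.1 and 2.2]{GK} show that
\[
\sum_{X/2<z\le 2X}e(\varphi(z+y)-\varphi(z+y'))\ll(mh/H)^{1/2}+XH/(mh).
\]
Thus $\sum_z|V(z,\beta)|^2\ll H^2m^{1/2}+HX\log X\ll HX\log X$, and \eqref{2.4} follows.
\end{proof}

Next let $P$ be large, put $L=\log P$, and write $g(\alpha)=\sum_{P<p\le2P}e(\alpha p^k)$.

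\begin{lemma}\label{lem2.2}
There is a constant $A>0$ with the following property. For each real $\alpha$, either $g(\alpha)\ll P^{1-1/(3k(k-1))+\eps}$, or there are coprime integers $a$ and $q\ge1$ with
\[
g(\alpha)\ll P^{3/5+\eps}+q^\eps PL^A(q+P^k|q\alpha-a|)^{-1/2}.
\]
\end{lemma}

\begin{proof}
By \cite[Lemma 2.2]{KW17}, the first bound holds unless there are coprime $a$ and $q$ with $1\le q\le P^{1/10}$ and $|q\alpha-a|\le P^{1/10-k}$. In that case the second bound is given by \cite[Theorem 2]{Kum06}.
\end{proof}

We need to restrict $p^k$ to a residue class. Let $\cZ(q)$ denote the group of $k$th powers of units modulo $q$. Take $w>k+1$, and put
\begin{equation}\label{2.5}
W=\prod_{p\le w}p^\gamma,\qquad Y=(2^k-1)P^k/W,\qquad \cI=\mathbb Z\cap(P^k/W-1,\,2^kP^k/W].
\end{equation}
For $b\in\cZ(W)$, represented by an integer in $[0,W)$, define
\[
\lambda_b(m)=W^{-1}|\cZ(W)|\,kp^{k-1}\log p
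\]
when $Wm+b=p^k$ with $P<p\le2P$, and $\lambda_b(m)=0$ otherwise. This function is supported on $\cI$.

\begin{lemma}\label{lem2.3}
Put $\sigma=1/(5k^2)$, and suppose that $P$ is large in terms of $w$. Then
\begin{equation}\label{2.6}
\sup_\alpha|\widehat\lambda_b(\alpha)-\widehat 1_\cI(\alpha)|\ll w^{-1/3}Y.
\end{equation}
Moreover, if $0\le f\le\lambda_b$ and $2P^{-\sigma/2}\le\tau\le1$, then any set of points spaced $1/Y$ apart modulo $1$ at which $|\widehat f|\ge\tau Y$ has $O(\tau^{-20})$ members. The implied constants are independent of $w$.
\end{lemma}

\begin{proof}
Put $B=3A+4$, and suppose that $|\widehat\lambda_b(\alpha)|\ge\tau Y$ with $P^{-\sigma}\le\tau\le L^{-B}$. We detect the congruence $p^k\equiv b\pmod W$ with additive characters. We also extend the weight to a smooth, compactly supported function of $p^k/P^k$ and apply Fourier inversion. This gives
\[
\widehat\lambda_b(\alpha)\ll P^{k-1}L\max_{1\le j\le W}\int_{-\infty}^{\infty}\Bigl|g\Bigl(\frac{\alpha+j}{W}+\frac{\xi}{P^k}\Bigr)\Bigr|\frac{{\rm d}\xi}{(1+|\xi|)^3}.
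\]
The range $|\xi|>1/\tau$ contributes $O(\tau^2P^k)$. Hence $|g(\alpha')|\gg \tau P/(WL)$ at some point $\alpha'=(\alpha+j)/W+\xi P^{-k}$ with $|\xi|\le1/\tau$. Lemma \ref{lem2.2} then supplies $a$ and $q$ with $q+P^k|q\alpha'-a|\ll(WL^{A+1}/\tau)^3$, and so
\begin{equation}\label{2.7}
q\le\tau^{-4}\quad\text{and}\quad\|q\alpha\|\le\tau^{-5}/Y.
\end{equation}

In particular, both $\widehat\lambda_b(\alpha)$ and $\widehat1_\cI(\alpha)$ are smaller than $YL^{-B}$ in modulus unless $\alpha=a/q+\beta$, with $(a,q)=1$, $q\le L^{4B}$ and $|\beta|\le L^{5B}/Y$. For such $\alpha$, the Siegel--Walfisz theorem yields
\begin{equation}\label{2.8}
\widehat\lambda_b(\alpha)=S(q,a)\widehat1_\cI(\beta)+O(YL^{-2B}),
\end{equation}
where $S(q,a)$ is the mean of $e(a(x^k-b)/(Wq))$ over the units $x$ modulo $Wq$ with $x^k\equiv b\pmod W$. Every element of $1+p^\gamma\mathbb Z_p$ is a $k$th power. So for $p\le w$, the integer $(x^k-b)/W$ is uniformly distributed modulo the power of $p$ dividing $q$. By the Chinese remainder theorem, $S(q,a)=0$ unless $(q,W)=1$. In the latter case $S(q,a)\ll q^{-1/3}$ by \cite[Lemma 8.5]{Hua65}. Since $S(1,a)=1$, and $\widehat1_\cI(\alpha)\ll q$ for $q>1$, we obtain \eqref{2.6}.

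Using \eqref{2.7} for $\tau\le L^{-B}$ and \eqref{2.8} for larger $\tau$, we also see that when $P^{-\sigma}\le\tau\le1$, the set on which $|\widehat\lambda_b|\ge\tau Y$ is covered by $O(\tau^{-9})$ arcs of length $1/Y$. Now let $\alpha_1,\dots,\alpha_R$ be points as in the second assertion. As $\widehat\lambda_b(0)\le2Y$, Cauchy's inequality gives
\[
(R\tau Y)^2\le2Y\sum_{i,j}|\widehat\lambda_b(\alpha_i-\alpha_j)|\le2Y\bigl(\tfrac14R^2\tau^2Y+O(R\tau^{-18}Y)\bigr),
\]
whence $R\ll\tau^{-20}$.
\end{proof}

\section{Sums of $k$th powers from diminishing ranges}
Given finite sets $\cA_1,\dots,\cA_r$ of integers, their \emph{power distribution} is the probability mass function of $x_1^k+\dots+x_r^k$, where the $x_i$ are chosen uniformly and independently from the $\cA_i$. We call the integer $r$ \emph{admissible} if there is a number $c>0$, and for each large $X$ there are numbers $Y_1,\dots,Y_r\in[X^c,X]$, with the following property. Whenever $\cA_i$ is a set of at least $Y_iX^{-c}$ integers in $(Y_i,2Y_i]$ for $1\le i\le r$, and $\mu$ is the power distribution of these sets, there is a function $F:\mathbb Z\to\mathbb C$, supported in $[0,2^{k+4}X^k]$, with
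\begin{equation}\label{3.1}
\int_0^1|\widehat F(\alpha)|\,{\rm d}\alpha\le X^{-k+1/k}\quad\text{and}\quad\sup_u|\mu(u)-F(u)|\le X^{-k-c}.
\end{equation}
Our goal in this section is to show that $2v+J+k$ is admissible, where
\begin{equation}\label{3.2}
v=\lceil k\log(2k/\delta)\rceil\quad\text{and}\quad J=\lceil\rho^{-1}k\log(k\delta)\rceil.
\end{equation}

We take $c$ sufficiently small in terms of $k$. We write $a\lesssim b$ to mean that $a\ll X^{Cc}b$ for some $C$ depending only on $k$, and not on $c$. A set of at least $ZX^{-c}$ integers in $(Z,2Z]$ is called \emph{full at $Z$}. We first recall what the classical diminishing ranges provide.

\begin{lemma}\label{lem3.1}
Let $l\le v$, let $Z=Z_1$ be large, and put $Z_{i+1}=\frac14Z_i^{1-1/k}$. Let $\mu$ be the power distribution of sets that are full at $Z_1,\dots,Z_l$, respectively. Then $\mu$ is supported in $[0,2^{k+1}Z^k]$, and any interval of length $D$ has $\mu$-measure $\lesssim(D+Z^{ke^{-l/k}})Z^{-k}$.
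\end{lemma}

\begin{proof}
The claim on the support is clear. If two tuples first differ in the $i$th place, then their sums of $k$th powers differ by at least $kZ_i^{k-1}-2(2Z_{i+1})^k\ge Z_l^{k-1}$. Each tuple has probability $\lesssim(Z_1\cdots Z_l)^{-1}\ll Z_l^{k-1}Z^{-k}$, and $Z_l^{k-1}\le Z^{ke^{-l/k}}$.
\end{proof}

We now introduce the main chain of ranges. For $-2\le j\le J$, put
\[
X_j=X^{(1-\rho/k)^{J-j}}\quad\text{and}\quad H_j=X_j^{1-\rho},
\]
and let $N_j$ be the power of $2$ in $(2^{k+2}X_j^k,2^{k+3}X_j^k]$. Thus $N_{j-1}\asymp X_j^{k-\rho}$, and $M_j=N_j/N_{j-1}$ is an integer with $M_j\asymp X_j^\rho$. Each $X_j$ is a fixed positive power of $X$, so every factor $X^{Cc}$ that we meet may be assumed smaller than $X_0^{\delta/10}$.

A function of \emph{level $j$} is a function on $\mathbb Z$ supported in $[0,N_j)$. For such functions we use the normalised norms $\|F\|_q=(N_j^{-1}\sum_u|F(u)|^q)^{1/q}$. An \emph{$\ell$-cell} is an interval $[t\ell,(t+1)\ell)$ with $t\in\mathbb Z$, and an \emph{$\ell$-step function} is one that is constant on each $\ell$-cell. For $1\le j\le J$, let $\cA_j$ be full at $X_j$, and define
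\[
T_jF(u)=\frac{M_j}{|\cA_j|}\sum_{x\in\cA_j}F(u-x^k),\qquad U_jF(u)=\frac1{H_j}\sum_{X_j<x\le2X_j}F(u-x^k).
\]
If $F$ has level $j-1$, then these functions have level $j$, and
\begin{equation}\label{3.3}
|T_jF|\lesssim U_j|F|,\qquad\|U_jF\|_\infty\ll\|F\|_\infty.
\end{equation}

An \emph{atom} of level $j$ is a function $e(\alpha u)\Phi(u)$, where $\alpha$ is real and $\Phi$ is an $N_{j-1}$-step function of level $j$ with $\|\Phi\|_2\le1$ and $\|\Phi\|_\infty\le X_j^\delta$. The \emph{weight} of a finite linear combination is the sum of the moduli of its coefficients. A \emph{residual} of level $j$ is a function $\min\{X_j^\delta,g+h\}$, in which $g$ and $h$ are non-negative and of level $j$, $g$ is an $N_{j-1}$-step function, $h$ is an $N_{j-2}$-step function, and
\begin{equation}\label{3.4}
\|g\|_1\le X_j^{-\delta},\qquad\|h\|_2^2\le X_j^{3\rho-2+2\delta}.
\end{equation}

We shall twice use the following consequence of the large sieve inequality: if $R$ is a positive integer, then
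\begin{equation}\label{3.5}
\sum_{0\le i<R}\ \sup_{i/R\le\beta\le(i+1)/R}\Bigl|\sum_{|m|<R}z_me(m\beta)\Bigr|^2\ll R\sum_{|m|<R}|z_m|^2.
\end{equation}

\begin{lemma}\label{lem3.2}
Let $1\le j\le J$, and let $F$ be an atom of level $j-1$. Then there are a combination $F'$ of atoms of level $j$, of weight $\lesssim1$, and a residual $E$ of level $j$, such that $|T_jF-F'|\lesssim E$.
\end{lemma}

\begin{proof}
Write $N=N_{j-1}$, $\ell=N_{j-2}$, $R=N/\ell$ and $H=H_j$, and note that $R\le X_j^\rho$. Define $I_t$ and $S_t$ by \eqref{2.1}, with $X_j$ in place of $X$. We work on $[0,N_j)$, and put $t=\lfloor u/N\rfloor$, so that a function of $t$ is an $N$-step function of level $j$. Both $T_jF$ and any combination $F'$ of weight $\lesssim 1$ are $\lesssim X_j^\delta$. It therefore suffices to arrange that $|T_jF-F'|\le g+h$, for step functions of the required kind that satisfy \eqref{3.4} with $\lesssim$ in place of $\le$.

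The sum defining $T_jF(u)$ may be restricted to $x\in I_t$, and then $-N<u-x^k<2N$. Let $F(u)=e(\alpha u)\Phi(u)$. Expanding $\Phi$ modulo $4N$, we have
\[
\Phi(u)=\sum_{-2N\le n<2N}\phi(n)D(n)e(nu/(4N))\qquad(-N\le u<3N),
\]
where $\phi$ has period $4R$, the sum of $|\phi|^2$ over a period is at most $1$, and $D(n)$ is the mean of $e(-ny/(4N))$ over $0\le y<\ell$. Write $n=n_0+4m+4Ri$ with $0\le n_0<4$ and $0\le m<R$. Then $D(n)\ll(1+|i|)^{-1}$. Hence on $[-N,3N)$ the function $F$ is a combination, of weight $O(\log X)$, of functions
\[
\sum_{0\le m<R}a_me((\beta+m/N)u)\quad\text{with}\quad\sum_m|a_m|^2\le1.
\]
By the triangle inequality, we need only decompose the contribution of one of these to $T_jF(u)$. This contribution is
\begin{equation}\label{3.6}
\sum_{0\le m<R}a_mb_m(t)e((\beta+m/N)u),\qquad b_m(t)=H^{-1}\sum_{x\in I_t}\omega(x)e(-mx^k/N),
\end{equation}
where $\omega(x)=HM_j|\cA_j|^{-1}1_{\cA_j}(x)e(-\beta x^k)$ satisfies $|\omega(x)|\lesssim1$. Let $\Xi$ be the set of $m$ with $|a_m|^2>X_j^{2\delta}/H$, so that $|\Xi|\le HX_j^{-2\delta}$.

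Consider first the terms with $m\notin\Xi$. The points $x^k/N$ with $x\in I_t$ lie in an interval of length $2$, and are spaced $\gg1/H$ apart. The large sieve therefore gives $\sum_m|b_m(t)|^2\lesssim(R+H)/H\ll X_j^\rho/H$. On each $\ell$-cell, let $h$ be the greatest modulus of the part of \eqref{3.6} with $m\notin\Xi$. By \eqref{3.5},
\[
\|h\|_2^2\ll\max_t\sum_{m\notin\Xi}|a_mb_m(t)|^2\lesssim X_j^{\rho+2\delta}H^{-2}=X_j^{3\rho-2+2\delta}.
\]

For $m\in\Xi$, let $d_m(t)$ be the sum of $|S_t(m-m')|$ over those $m'\in\Xi$ with $|m-m'|>\kappa H$. By \eqref{2.3}, we have $\|d_m\|_1\lesssim|\Xi|/H\le X_j^{-2\delta}$. Selberg's inequality (see \cite[Chapter 1]{Mont}) states that for non-zero vectors $y_m$ in an inner product space,
\[
\sum_m|\langle\omega,y_m\rangle|^2\Bigl(\sum_{m'}|\langle y_m,y_{m'}\rangle|\Bigr)^{-1}\le\langle\omega,\omega\rangle.
\]
We apply it to the functions $e(mx^k/N)$ on $I_t$, using \eqref{2.2} when $|m-m'|\le\kappa H$. Thus
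\begin{equation}\label{3.7}
\sum_{m\in\Xi}\frac{|b_m(t)|^2}{1+d_m(t)}\lesssim1.
\end{equation}
Let $g_1(t)$ be the sum of $|a_mb_m(t)|$ over those $m\in\Xi$ with $d_m(t)>1$. Then \eqref{3.7} and Cauchy's inequality give $g_1(t)^2\lesssim\sum_{m\in\Xi}|a_m|^2d_m(t)$, and so $\|g_1\|_1\le\|g_1\|_2\lesssim X_j^{-\delta}$.

Finally, for $m\in\Xi$, put $\Phi_m(t)=b_m(t)$ when $d_m(t)\le1$, and $\Phi_m(t)=0$ otherwise. By \eqref{3.7} we have $\sum_m\|\Phi_m\|_2^2\lesssim1$, and hence $\sum_m|a_m|\,\|\Phi_m\|_2\lesssim1$. Let $\Phi_m'$ be the restriction of $\Phi_m$ to the set on which $|\Phi_m|\le X_j^\delta\|\Phi_m\|_2$. Then
\[
\sum_{m\in\Xi}a_m\Phi_m'(t)e((\beta+m/N)u)
\]
is a combination of atoms of level $j$ of weight $\lesssim1$. Also $\|\Phi_m-\Phi_m'\|_1\le X_j^{-\delta}\|\Phi_m\|_2$, so that $g_2=\sum_m|a_m(\Phi_m-\Phi_m')|$ satisfies $\|g_2\|_1\lesssim X_j^{-\delta}$. The lemma follows on taking $g=g_1+g_2$.
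\end{proof}

A residual is small in mean. We shall show that it becomes small everywhere once a few more variables have been added. The first of these variables is handled by the following lemma.

\begin{lemma}\label{lem3.3}
Let $1\le j\le J$, and let $\ell$ be a divisor of $N_{j-1}$ with $N_{j-1}/\ell\le X_j^{2\rho}$. If $f\ge0$ is an $\ell$-step function of level $j-1$, then there is an $\ell$-step function $f'\ge0$ of level $j$ with
\[
U_jf\lesssim\|f\|_1+f'\quad\text{and}\quad\|f'\|_2^2\le H_j^{-1}\|f\|_2^2.
\]
\end{lemma}

\begin{proof}
Put $N=N_{j-1}$ and $R=N/\ell$. Regard $f$ as a step function of $u/N$ on $\mathbb R/\mathbb Z$, and convolve it with a suitable constant multiple of the Fej\'er kernel of order $R$. This gives a non-negative polynomial $\sum_{|m|<R}a_me(mu/N)$ which is at least $f(u)$ for every integer $u$, and which has $a_m\ll\|f\|_1$ and $\sum|a_m|^2\ll\|f\|_2^2$. With $t=\lfloor u/N\rfloor$, it follows that
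\[
U_jf(u)\le\sum_{|m|<R}a_mS_t(-m)e(mu/N).
\]
By \eqref{2.2}, the terms with $|m|\le\kappa H_j$ contribute $\lesssim\|f\|_1$. On each $\ell$-cell in $[0,N_j)$, let $f''$ be the greatest modulus of the sum of the other terms. Then \eqref{3.5} and \eqref{2.4} give
\[
\|f''\|_2^2\ll M_j^{-1}\sum_{\kappa H_j<|m|<R}|a_m|^2\sum_t|S_t(m)|^2\ll(\log X)^3H_j^{-1}\|f\|_2^2,
\]
and we may take $f'=f''/(\log X)^2$.
\end{proof}

For the later variables we count consecutive differences. This device is used by Ruzsa, Shakan, Solymosi and Szemer\'edi \cite{RSSS} to bound sumsets of convex sets.

\begin{lemma}\label{lem3.4}
Let $1\le j\le J$, and suppose that $\ell\le X_j^{k-2}$ and $1\le V\le H_j/10$. If $\mathcal B\subseteq[0,N_{j-1})$ is a union of $B$ $\ell$-cells, then the set of $u$ with $U_j1_{\mathcal B}(u)>1/V$ meets $O(V^3B^2H_j^{-2})$ $\ell$-cells.
\end{lemma}

\begin{proof}
Number the cells of $\mathcal B$ from right to left. For such an integer $u$, let $x_1<\dots<x_R$ be the integers $x\in(X_j,2X_j]$ with $u-x^k\in\mathcal B$, and let $n_i$ be the number of the cell containing $u-x_i^k$. Then
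\[
R>H_j/V,\qquad x_R-x_1\ll H_j,\qquad 1\le n_1<\dots<n_R\le B.
\]
So, for a suitable constant $C$, at least half of the indices $i<R$ satisfy both $x_{i+1}-x_i\le CV$ and $n_{i+1}-n_i\le CBV/H_j$. In this way $u$ gives rise to $\gg H_j/V$ distinct triples $(n_i,n_{i+1},x_{i+1}-x_i)$, out of a total of $O(V^2B^2/H_j)$ possible triples.

A triple $(n,n',d)$ determines $(x_i+d)^k-x_i^k$ to within $\ell$. Consecutive values of $(x+d)^k-x^k$ differ by $\gg X_j^{k-2}$, so there are $O(1)$ possibilities for $x_i$, and hence for the $\ell$-cell containing $u$. The lemma follows on choosing one $u$ from each cell that is met, and counting triples.
\end{proof}

\begin{lemma}\label{lem3.5}
Put $\nu=\lfloor\log k\rfloor$. If $1\le j<J-\nu$ and $E$ is a residual of level $j$, then
\[
\|U_{j+\nu+1}\cdots U_{j+1}E\|_\infty\lesssim X_j^{-\delta}.
\]
\end{lemma}

\begin{proof}
We have $E\le g+h$, where $g$ and $h$ are as in \eqref{3.4} and are now both bounded by $X_j^\delta$. We first show, assuming only that $j+\nu\le J$, that
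\begin{equation}\label{3.8}
\|U_{j+\nu}\cdots U_{j+1}h\|_\infty\lesssim X_j^{-\delta}.
\end{equation}
Put $\ell=N_{j-2}$, so that $N_j/\ell\le X_{j+1}^{2\rho}$. Since $\|h\|_1\le X_j^{-\delta}$, Lemma \ref{lem3.3} gives $U_{j+1}h\lesssim X_j^{-\delta}+h'$, with $\|h'\|_2^2\le X_j^{4\rho-3+2\delta}$. The set $\mathcal B_1$ on which $h'>X_j^{-\delta}$ is a union of $B_1$ $\ell$-cells. As $N_{j+1}/\ell\le X_j^{3\rho+\delta}$, we find from \eqref{1.5} that
\begin{equation}\label{3.9}
B_1\le X_j^{7\rho-3+5\delta}=H_j^2X_j^{-13\delta}.
\end{equation}
Moreover, by \eqref{3.3} we have $U_{j+1}h\lesssim X_j^{-\delta}+X_j^\delta1_{\mathcal B_1}$.

Since $k(1-\rho/k)^4<k-2$, we have $\ell\le X_{j+i}^{k-2}$ for $i\ge2$. We may therefore apply Lemma \ref{lem3.4} repeatedly with $V=X_j^{2\delta}$. For $2\le i\le\nu$, we obtain a union $\mathcal B_i\subseteq[0,N_{j+i})$ of $B_i$ $\ell$-cells with
\[
U_{j+i}1_{\mathcal B_{i-1}}\ll X_j^{-2\delta}+1_{\mathcal B_i}\quad\text{and}\quad B_i\le X_j^{7\delta}H_j^{-2}B_{i-1}^2.
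\]
Thus each of the numbers $X_j^{7\delta}H_j^{-2}B_i$ is at most the square of its predecessor, and by \eqref{3.9} the first is at most $X_j^{-6\delta}$. But $2^{\nu-1}\delta\ge1$ and $H_j^2\le X_j$. Hence $B_\nu<1$, so that $\mathcal B_\nu$ is empty, and \eqref{3.8} follows.

Turning to $g$, we have $\|g\|_2^2\le\|g\|_1\|g\|_\infty\le1$. Lemma \ref{lem3.3} and \eqref{3.3} give
\[
U_{j+1}g\lesssim X_j^{-\delta}+\min\{X_{j+1}^\delta,g'\},
\]
where $g'$ is an $N_{j-1}$-step function with $\|g'\|_2^2\le X_{j+1}^{\rho-1}\le X_{j+1}^{3\rho-2}$. The bound \eqref{3.8}, with $j+1$ in place of $j$, applies to the last term. In view of \eqref{3.3}, this completes the proof.
\end{proof}

\begin{lemma}\label{lem3.6}
With $v$ and $J$ defined by \eqref{3.2}, the integer $2v+J+k$ is admissible.
\end{lemma}

\begin{proof}
We use the $J$ ranges $X_1,\dots,X_J$, two copies of the ranges of Lemma \ref{lem3.1} with $(Z,l)=(X_0,v)$, and one copy with $(Z,l)=(X,k)$. Given full sets at all of these, let $\mu_1$, $\mu_2$ and $\mu_3$ be the power distributions of the last three groups. The function $F_0=N_0\,\mu_1*\mu_2$ has level $0$, and the power distribution $\mu$ of all the sets satisfies
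\[
N_J\mu=(T_J\cdots T_1F_0)*\mu_3.
\]
Expanding modulo $N_0$, we express $F_0$ as a combination of the atoms $e(au/N_0)1_{[0,N_0)}(u)$. By Cauchy's inequality, Parseval's identity and Lemma \ref{lem3.1}, its weight is
\[
\sum_{a=1}^{N_0}|\widehat\mu_1(a/N_0)\widehat\mu_2(a/N_0)|\le N_0\bigl(\sup\mu_1\cdot\sup\mu_2\bigr)^{1/2}\lesssim X_0^{ke^{-v/k}}\le X_0^{\delta/2}.
\]
Lemma \ref{lem3.2} now gives, in succession, decompositions $T_jF_{j-1}=F_j+E_j$ for $1\le j\le J$. Here $F_j$ is a combination of atoms of level $j$, and $|E_j|$ is bounded by a combination of residuals of level $j$, each combination having weight $\lesssim X_0^{\delta/2}$. Put $F=N_J^{-1}F_J*\mu_3$. This function is supported in $[0,2^{k+4}X^k]$, and
\begin{equation}\label{3.10}
N_J(\mu-F)=\sum_{j=1}^J(T_J\cdots T_{j+1}E_j)*\mu_3.
\end{equation}

By \eqref{3.3} and Lemma \ref{lem3.5}, the terms with $j<J-\nu$ are everywhere $\lesssim X_0^{-\delta/2}$. When $j\ge J-\nu$, we have $N_{j-2}\ge X^{k/2}$, so Lemma \ref{lem3.1} shows that intervals of length $N_{j-2}$ have $\mu_3$-measure $\lesssim N_{j-2}/N_J$. For $g$ and $h$ as in \eqref{3.4}, it follows that
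\[
(g+h)*\mu_3\lesssim(N_j/N_J)\|g+h\|_1\ll(N_j/N_J)X_j^{-\delta}.
\]
The operator $T_J\cdots T_{j+1}$ is convolution with a positive measure of mass $N_J/N_j$, so these terms of \eqref{3.10} are also $\lesssim X_0^{-\delta/2}$. When $c$ is small enough, we obtain the second inequality of \eqref{3.1}.

It remains to estimate $\widehat F$. Let $\cA$ be the first set of the group defining $\mu_3$, which is full at $X$, and put $G(\beta)=|\cA|^{-1}\sum_{x\in\cA}e(\beta x^k)$. Then $|\widehat\mu_3|\le|G|$. Let $e(\alpha u)\Phi(u)$ be an atom of level $J$, and put $\ell=N_{J-1}$. For $-\ell/2\le i<\ell/2$, we have
\[
\int_{i/\ell}^{(i+1)/\ell}|\widehat\Phi(\beta)|^2\,{\rm d}\beta\ll\frac{N_J}{(1+|i|)^2},\qquad\int_{i/\ell}^{(i+1)/\ell}|G(\beta-\alpha)|^2\,{\rm d}\beta\ll\frac{X^{1-k}}{|\cA|}\lesssim N_J^{-1}.
\]
The first bound holds because $\widehat\Phi(\beta)$ is the product of $\sum_t\Phi(t\ell)e(t\ell\beta)$ and a geometric sum of length $\ell$. The second follows from the mean value theorem for exponential sums with well-spaced frequencies, since the numbers $x^k$ are at least $X^{k-1}$ apart and $\ell\ge X^{k-1}$. By Cauchy's inequality, $\int_0^1|\widehat\Phi(\beta+\alpha)G(\beta)|\,{\rm d}\beta\lesssim1$. Therefore
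\[
\int_0^1|\widehat F(\beta)|\,{\rm d}\beta\lesssim X^{-k}X_0^{\delta/2}.
\]
By \eqref{3.2} we have $X_0^{\delta/2}\le X^{1/(2k)}$, and so the first inequality of \eqref{3.1} also holds.
\end{proof}

\section{A criterion for solubility}
In this section we show that $12k$ primes from $\cP$ complete any admissible collection of variables. We first choose their residue classes. As in \cite{LP} and \cite{Shao}, this is done by induction on the prime factors of the modulus.

\begin{lemma}\label{lem4.1}
Let $q$ be a product of the numbers $p^\gamma$ over finitely many distinct primes $p$. Suppose that $l\ge3k$ and $n\equiv2l\pmod{(q,K(k))}$. Let $\psi_1,\dots,\psi_{2l}$ be real functions on $\cZ(q)$, with means $\overline\psi_1,\dots,\overline\psi_{2l}$. Then there are $b_1,\dots,b_{2l}\in\cZ(q)$ with $b_1+\dots+b_{2l}\equiv n\pmod q$ and
\begin{equation}\label{4.1}
\psi_{2i-1}(b_{2i-1})+\psi_{2i}(b_{2i})\ge\overline\psi_{2i-1}+\overline\psi_{2i}\qquad(1\le i\le l).
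\end{equation}
\end{lemma}

\begin{proof}
Suppose that the conclusion holds for coprime moduli $q_1$ and $q_2$. We have $\cZ(q_1q_2)=\cZ(q_1)\times\cZ(q_2)$. Choose the first coordinates of the $b_i$ by applying the lemma to the means of the $\psi_i$ over the second coordinate. Then fix these, and apply the lemma modulo $q_2$. This gives the conclusion for $q_1q_2$, so we may suppose that $q=p^\gamma$.

If $(p-1)\mid k$, then $\cZ(q)=\{1\}$ and there is nothing to prove. Otherwise $p$ is odd, and $\cZ(q)$ consists of $z=(p-1)/(k,p-1)\ge2$ residues that are distinct modulo $p$. List the values of $\psi_{2i-1}$ in decreasing order and those of $\psi_{2i}$ in increasing order. In some position the two entries have sum at least $\overline\psi_{2i-1}+\overline\psi_{2i}$. Hence there are non-empty sets $\mathcal U_{2i-1},\mathcal U_{2i}\subseteq\cZ(q)$, with $|\mathcal U_{2i-1}|+|\mathcal U_{2i}|=z+1$, such that \eqref{4.1} holds on $\mathcal U_{2i-1}\times\mathcal U_{2i}$. By the Cauchy--Davenport--Chowla theorem \cite[Lemma 2.14]{Vau}, the sumset $\mathcal U_1+\dots+\mathcal U_{2l}$ has at least $\min\{q,1+l(z-1)\}$ elements. Since
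\[
l(z-1)\ge\tfrac32kz\ge\tfrac32p^\theta(p-1)\ge q,
\]
it contains $n$.
\end{proof}

\begin{lemma}\label{lem4.2}
Suppose that $r$ is admissible, with associated constant $c$, and that $s\ge r+12k$. Let $\cP$ satisfy \eqref{1.4}, and let $\cQ$ be a set of primes with at least $X^{1-c/2}$ members in $(X,2X]$ for all large $X$. Then every sufficiently large $n\equiv s\pmod{K(k)}$ has a representation \eqref{1.1} with $p_i\in\cP$ for $i\le12k$, and $p_i\in\cQ$ for $i>12k$.
\end{lemma}

\begin{proof}
Choose $\zeta>0$ so that the left hand side of \eqref{1.4} exceeds $\frac12+\zeta$. We take $\eta>0$ small in terms of $k$ and $\zeta$, then $w$ large in terms of $\eta$, and finally $n$ large. Define $P$ by $n=6k(2^k+1)P^k$, put $X=P/\log P$, and recall \eqref{2.5}. The midpoint of $\cI$ is $m_0+O(1)$, where $m_0=n/(12kW)$.

Let $Y_1,\dots,Y_r$ be the ranges associated with $X$. Take $\cA_i$ to be a largest subset of $\cQ\cap(Y_i,2Y_i]$ lying in a single class modulo $W$. Then $|\cA_i|\ge Y_iX^{-c}$. The power distribution $\mu$ of these sets is supported in one class $b_0$ modulo $W$, where $0\le b_0<W$, and it has an approximation $F$ satisfying \eqref{3.1}. Put $\mu_0(m)=\mu(Wm+b_0)$ and $F_0(m)=F(Wm+b_0)$. Restriction to a progression does not increase the $L^1$-norm of the Fourier transform, so
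\begin{equation}\label{4.2}
\sup|\mu_0-F_0|\le X^{-k-c},\qquad\sup|\widehat F_0|\le2,\qquad\int_0^1|\widehat F_0(\alpha)|\,{\rm d}\alpha\le X^{-k+1/k}.
\end{equation}
We set $s-r-12k$ of the variables equal to a fixed prime $p_0\in\cQ$ with $p_0>w$, and put $n_1=n-(s-r-12k)p_0^k-b_0$. Then $n_1\equiv12k\pmod{K(k)}$.

For $b\in\cZ(W)$, let $\lambda_b^{\cP}$ be the part of $\lambda_b$ arising from primes in $\cP$, and put $\psi(b)=Y^{-1}\sum_m\lambda_b^\cP(m)$. The mean of $\psi$ exceeds $\frac12+\zeta$. By Lemma \ref{lem4.1}, there are $b_1,\dots,b_{12k}\in\cZ(W)$ for which $n_2=(n_1-b_1-\dots-b_{12k})/W$ is an integer and
\begin{equation}\label{4.3}
\psi(b_{2i-1})+\psi(b_{2i})\ge1+2\zeta\qquad(1\le i\le6k).
\end{equation}
Write $f_i=\lambda_{b_i}^\cP$. It suffices to prove that $R=\mu_0*f_1*\dots*f_{12k}(n_2)$ is positive.

Following Green \cite{Green}, we replace the $f_i$ by bounded functions. For each $i$ choose a maximal $1/Y$-spaced subset of $\{\alpha:|\widehat f_i(\alpha)|\ge\eta Y\}$, and let $\Gamma$ be the union of these sets. By Lemma \ref{lem2.3}, we have $|\Gamma|\ll\eta^{-20}$. Let $\chi$ be the uniform probability distribution on
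\[
\mathcal B=\{m\in\mathbb Z:|m|\le\eta Y\text{ and }\|m\alpha\|\le\eta\text{ for all }\alpha\in\Gamma\},
\]
and put $f_i'=f_i*\chi*\chi$. The pigeonhole principle gives $|\mathcal B|\ge\eta Y\lceil1/\eta\rceil^{-|\Gamma|}$. Hence, by \eqref{2.6} and our choice of $w$,
\[
0\le f_i'\le\lambda_{b_i}*\chi*\chi\le1+O(w^{-1/3}Y/|\mathcal B|)\le1+\eta.
\]
Also, $f_i'$ has sum $\psi(b_i)Y$, and is supported within $(\frac12+3\eta)Y$ of $m_0$.

When $|u-2m_0|\le\zeta Y$, the functions $f_{2i-1}'(m)$ and $f_{2i}'(u-m)$ are supported in a common set of at most $(1+\zeta+7\eta)Y$ integers $m$. We have $yz\ge(1+\eta)(y+z-1-\eta)$ for $0\le y,z\le1+\eta$. It therefore follows from \eqref{4.3} that $f_{2i-1}'*f_{2i}'(u)\ge\frac12\zeta Y$. Now $n_2=12km_0+o(Y)$, and $\mu_0$ is a probability distribution supported on integers of size $o(Y)$. Consequently
\begin{equation}\label{4.4}
R'=\mu_0*f_1'*\dots*f_{12k}'(n_2)\ge c_1Y^{12k-1},
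\end{equation}
where $c_1>0$ depends only on $k$ and $\zeta$.

Put $D=f_1*\dots*f_{12k}-f_1'*\dots*f_{12k}'$. Then $\sum_m|D(m)|\ll Y^{12k}$, and so \eqref{4.2} gives
\begin{equation}\label{4.5}
|R-R'|\le\int_0^1|\widehat F_0(\alpha)\widehat D(\alpha)|\,{\rm d}\alpha+o(Y^{12k-1}).
\end{equation}
Here $\widehat D=\widehat f_1\cdots\widehat f_{12k}(1-\widehat\chi^{\,24k})$. Write $\Theta(\alpha)=Y^{-1}\max_i|\widehat f_i(\alpha)|$, so that $\Theta\le2$. If $\Theta(\alpha)\ge\eta$, then $\alpha$ lies within $1/Y$ of $\Gamma$, and $\widehat\chi(\alpha)=1+O(\eta)$. Thus, for every $\alpha$,
\[
\widehat D(\alpha)\ll\min\{\eta,\Theta(\alpha)\}\,\Theta(\alpha)^{12k-1}Y^{12k}.
\]
Let $\mathfrak M$ be the set of $\alpha\in[0,1)$ with $\Theta(\alpha)\ge2P^{-\sigma/2}$, and let $\mathfrak m$ be its complement. By Lemma \ref{lem2.3}, for $2P^{-\sigma/2}\le\tau\le1$ the set on which $\Theta\ge\tau$ has measure $O(\tau^{-20}/Y)$. A dyadic decomposition and the second bound of \eqref{4.2} then show that
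\[
\int_{\mathfrak M}|\widehat F_0\widehat D|\,{\rm d}\alpha\ll\eta Y^{12k-1},
\]
with an implied constant depending only on $k$. Since $\sigma=1/(5k^2)$, the third bound of \eqref{4.2} gives
\[
\int_{\mathfrak m}|\widehat F_0\widehat D|\,{\rm d}\alpha\ll Y^{12k}P^{-6/(5k)}X^{-k+1/k}=o(Y^{12k-1}).
\]
When $\eta$ is small enough, we conclude from \eqref{4.4} and \eqref{4.5} that $R>0$.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}
It remains to count the variables and to verify the density condition.

\begin{proof}[Proof of Theorem \ref{th2}]
By Lemmata \ref{lem3.6} and \ref{lem4.2}, the conclusion holds whenever $s\ge2v+J+13k$. From \eqref{1.5} we have $\rho^{-1}=\frac95+O(1/\log k)$, and so \eqref{3.2} gives
\[
2v=2k(\log k+\log\log k)+O(k),\qquad J=\tfrac95k(\log k-\log\log k)+O(k).
\]
Hence
\[
2v+J+13k=\tfrac{19}5k\log k+\tfrac15k\log\log k+O(k).
\]
For large $k$, this is smaller than the right hand side of \eqref{1.3}.
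\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
A set $\cP$ satisfying \eqref{1.4} has $\gg X/\log X$ members in $(X,2X]$ for large $X$, so Theorem \ref{th2} applies with $\cQ=\cP$. We therefore need only check \eqref{1.4}.

If $\cP$ has relative density $d$, then partial summation and the prime number theorem show that the left hand side of \eqref{1.4} equals $d$. This settles the first case. Suppose instead that $\cP$ has lower relative density at least $d=1-2/(3k)$. Since $p^{k-1}\log p$ increases with $p$, a comparison with the smallest primes gives
\[
k\sum_{\substack{p\le2X\\ p\in\cP}}p^{k-1}\log p\ge(d^k+o(1))(2X)^k\qquad(X\to\infty).
\]
The primes $p\le X$ contribute at most $(1+o(1))X^k$. The left hand side of \eqref{1.4} is thus at least $(2^kd^k-1)/(2^k-1)$. This tends to $e^{-2/3}>\frac12$ as $k\to\infty$, and the theorem follows.
\end{proof}

\end{document}
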